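# The number of favourite sites of simple random walk, and their exact rate of escape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of sites that have been a most visited site of simple random walk on $\mathbb Z$ by time $n$ is almost surely asymptotic to a constant times $(\log n)^3$. This answers a question of Erdős and Révész. We also determine the rate of escape of the most visited site by an integral test, for simple random walk, Brownian motion and skew Brownian motion.

## 1. Introduction

Let $S$ be simple symmetric random walk on $\mathbb Z$. Put $\xi(n,x)=\#\{0\le k\le n:S_k=x\}$ and $\xi^*(n)=\max_x\xi(n,x)$. The maximizers are the *favourite sites* at time $n$. Their study was begun by Erdős and Révész [6] and by Bass and Griffin [2]. The number of simultaneous favourites was settled by Tóth [15] and Ding and Shen [5]. We address two other original questions.

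**How many sites ever become favourite?** Let $\alpha(n)$ be the number of sites that are favourite at some time $k\le n$. Erdős and Révész asked whether, for some constant $c$, almost surely $\alpha(n)\le(\log n)^c$ for all large $n$. The survey of Shi and Tóth [14, §3.6] lists this as open and records only Adelman's unpublished bound $\alpha(n)\ge c\log n$. I know of no later progress.

Let $B$ be standard Brownian motion, and set
$$H_m(T)=\sum_{\emptyset\ne F\subset\{0,T/m,\dots,T\}}(-1)^{|F|+1}\exp\Big(-\sqrt{2/\pi}\;E\max_{t\in F}B_t\Big).$$

**Theorem 1.** *The limits $H(T)=\lim_mH_m(T)$ and $\kappa=\lim_{T\to\infty}H(T)/T$ exist, with $1/(4\pi^2)\le\kappa\le e^2/\pi^2$. Almost surely,*
$$\lim_{n\to\infty}\frac{\alpha(n)}{(\log n)^3}=\frac{\kappa}{24}.$$

**How fast do the favourites escape?** Let $V(n)$ be any favourite site at time $n$. Bass and Griffin proved that $|V(n)|\to\infty$ and asked for the exact rate. The best known result is
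$$\liminf_{n\to\infty}\frac{|V(n)|}{\sqrt n\,(\log n)^{-\gamma}}=\begin{cases}0,&\gamma\le1\quad\text{(Lifshits and Shi [10])},\\ \infty,&\gamma>1\quad\text{(Bass [1])},\end{cases}\tag{1}$$
together with its Brownian analogue.

We also treat skew Brownian motion with parameter $\beta\in(0,1)$. Borodin and Salminen [3] found the law of its maximal local time and suggested favourite sites as an application. Its occupation density $\ell(t,x)$ jumps at $x=0$ unless $\beta=1/2$. We let $\ell(t,0)$ be the larger one-sided limit, so that $\ell^*(t)=\max_x\ell(t,x)$ is attained.

**Theorem 2.** *Let $q=2$ for simple random walk and Brownian motion, and $q=1$ for skew Brownian motion with $\beta\neq1/2$. Let $f>0$ decrease to $0$, with $\sqrt t f(t)$ nondecreasing. Almost surely, for every choice of favourite sites $V(t)$,*
$$\liminf_{t\to\infty}\frac{|V(t)|}{\sqrt t\,f(t)}=\begin{cases}\infty\\0\end{cases}\quad\text{according as}\quad\int^\infty f(t)^{q/2}\,\big(\log f(t)\big)^2\,\frac{dt}t\ \begin{cases}<\infty\\=\infty.\end{cases}$$

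For example, for the walk, $\liminf |V(n)|\,n^{-1/2}\log n\,(\log\log n)^\gamma$ is $0$ if $\gamma\le3$ and $\infty$ if $\gamma>3$.

**Idea.** A site with $r$ visits is favourite only if it wins on each of about $\log r$ spatial scales. Its narrowest relative margin is of order $1/\log r$, and this margin is lost after about $r/\log^2r$ further visits. So each doubling of the maximal local time produces about $\log^2r$ favourites.

As in Bass [1], we regard later excursions as a moving barrier for earlier ones. We compute the effect of this random barrier to first order on every scale, adapting the martingale method of Denisov, Sakhanenko and Wachtel [4]. The constant $\kappa$ is analogous to Pickands' constant [11].

**Quoted results.** Besides textbook tools, the Ray–Knight theorem and excursion theory [13], and (1), we use the following.

* Almost surely, for large $n$, we have $\sqrt n/\log\log n\le\xi^*(n)\le\sqrt n\log\log n$, and likewise for Brownian motion (Kesten [8]). The modulus of skew Brownian motion is reflected Brownian motion, so these bounds hold for it up to constants.
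* The walk and Brownian motion can be coupled so that, almost surely,
$$\sup_{x\in\mathbb R}|\xi(\lfloor t\rfloor,\lfloor x\rfloor)-\ell(t,x)|=o(t^{1/3}).\tag{2}$$
This is Révész's theorem [12] combined with the modulus of continuity of local time; see [2, §5].
* The edge crossings of the walk form branching processes [9], as recalled in §4. These have the usual diffusion limits, with or without immigration [7].

Constants $c,C$ may change from line to line. We write $\pm a$ for a quantity of modulus at most $a$.

## 2. A branching process below a moving barrier

All offspring variables have law $P(j)=2^{-j-1}$, $j\ge0$, with mean 1 and variance 2. Fix $\iota\in\{0,1\}$, $R\ge1$ and a real sequence $(b_k)$, the *barrier*. Let $Z_0$ be deterministic, and let $Z_k$ be the total offspring of $Z_{k-1}+\iota$ individuals. Put
$$Y_k=\frac{R-2Z_k}{2\sqrt R},\qquad \Delta_k=Y_k-Y_{k-1},$$
$$\tau=\inf\{k\ge1:Z_{k-1}+Z_k>R+2\sqrt R\,b_k\}=\inf\{k\ge1:\tfrac12(Y_{k-1}+Y_k)<-b_k\},$$
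$$p_k=P(\tau>k),\qquad h_k=E[Y_k;\tau>k].$$
We say that the process *survives* to time $k$ if $\tau>k$.

Given the past, $\Delta_k$ has mean $-\iota/\sqrt R$ and variance $1-2Y_{k-1}/\sqrt R+2\iota/R$. Its fourth moment is bounded when $Z_{k-1}\le2R$. The martingale central limit theorem therefore gives the following.

**(IP)** Let $m\to\infty$ and $m/R\to0$. If $Y_0/\sqrt m\to y$, then $Y_{\lfloor mt\rfloor}/\sqrt m\Rightarrow y+B_t$. Hence, if the barrier is $o(\sqrt m)$ for $m$ steps, the probability of surviving them is $\Psi(Y_0^+/\sqrt m)+o(1)$, where $\Psi(u)=P(|B_1|\le u)$. This is uniform in $Y_0$, since survival is monotone in $Y_0$.

We work under the hypothesis that, for an integer $d$ and some $\eta\le1/2$,
$$d_0\le d\le R,\qquad |Y_0|\le\sqrt d,\qquad |b_k|\le\eta\sqrt{k\vee d}\quad(k\le R).\tag{3}$$
It implies $Z_{k-1}\le2R$ on $\{\tau\ge k\}$ for $k\le R$.

**Lemma 3.** *There are absolute constants $d_0,C$ such that for all $\varepsilon,p\in(0,1/10)$ there is $\eta>0$ with the following property. Suppose that (3) holds, $p_d\ge p$, and $d/\eta\le k\le k'\le\min(2k,\eta R)$. Then*
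$$h_k=(\sqrt{\pi/2}\pm\varepsilon)\sqrt k\,p_k,\qquad E[Y_k^-;\tau>k]\le\varepsilon h_k,\qquad E[Y_k^2;\tau>k]\le Ckp_k.\tag{4}$$
*Moreover, for some $\tilde b$ between the minimum and maximum of $b$ on $[k,k']$,*
$$\log\frac{h_{k'}}{h_k}=\tilde b\Big[\sqrt{\tfrac2\pi}\Big(\frac1{\sqrt k}-\frac1{\sqrt{k'}}\Big)\pm\frac\varepsilon{\sqrt k}\Big]\pm C\big(k^{-1/4}+\sqrt{k/R}\big).\tag{5}$$

*Proof.* All times below lie in $[d,\sqrt\eta R]$, with $d_0$ large and $\eta$ small.

*Step 1: doubling.* The events $\{\tau>k\}$ and $\{Y_k\ge\sqrt k\}$ are decreasing in the offspring variables. By Harris' inequality and (IP),
$$P(Y_k\ge\sqrt k\mid\tau>k)\ge P(Y_k\ge\sqrt k)\ge1/50.\tag{6}$$
For any fixed integer $L\ge2$, (IP) then gives $p_{Lk}\ge cL^{-1/2}p_k$ with $c$ absolute, provided $d_0$ and $1/\eta$ are large enough. We can therefore fix $L_0$, and then $d_0$, so that $p_{L_0k}\ge4p_k/L_0$.

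*Step 2: second moments.* Let $a_k=E[Y_k^2\mid\tau>k]/k$. Given $\tau>k$, the increment $Y_{k'\wedge\tau}-Y_k$ has second moment at most $Ck'$. Thus
$$k'a_{k'}p_{k'}\le(2ka_k+Ck')p_k.$$
Step 1 gives $a_{L_0k}\le a_k/2+C$, and $a_{k'}\le C(1+a_k)$ for $k\le k'\le L_0k$. Also $a_d\le C/p$. Hence $a_k\le C$ for $k\ge d/\sqrt\eta$, once $\eta$ is small in terms of $p$.

*Step 3: increments of $h$.* Let $d<k\le k'$. Optional stopping gives
$$h_{k'}-h_k=E[-Y_\tau;k<\tau\le k']\pm k'p_k/\sqrt R.$$
By the definition of $\tau$,
$$b_\tau-|\Delta_\tau|\le-Y_\tau\le b_{\tau-1}+|\Delta_{\tau-1}|+|\Delta_\tau|.$$
Fourth moments give $E[\max_{k\le j\le k'\wedge\tau}|\Delta_j|\mid\tau\ge k]\le Ck'^{1/4}$, and Step 1 gives $p_{k-1}\le Cp_k$. Therefore
$$h_{k'}-h_k=\tilde b\,(p_k-p_{k'})\pm C(k'^{1/4}+k'/\sqrt R)\,p_k.\tag{7}$$
On $\{\tau>k\}$ we have $Y_k\ge-b_k-|\Delta_k|$, so also
$$E[Y_k^-;\tau>k]\le(\eta\sqrt k+C)p_k.\tag{8}$$

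*Step 4: conclusion.* Fix a large $L$ and put $l=\lfloor k/L\rfloor$, where $k\ge d/\eta$. Here $o(\cdot)$ refers to $\eta\to0$. By (6) and (8), $h_l\ge c\sqrt l\,p_l$. Hence $h_k=(1+o(1))h_l$ by (7).

Since $|\Psi(u)-\sqrt{2/\pi}\,u|\le u^2$, the Markov property, (IP), Step 2 and (8) give
$$p_k=\sqrt{2/\pi}\,\frac{h_l}{\sqrt{k-l}}+O(p_l/L)+o(p_l)=\sqrt{2/\pi}\,\frac{h_k}{\sqrt k}\big(1+O(L^{-1/2})+o(1)\big).$$
Together with Step 2 and (8), this proves (4). For $k'\le2k$, (7) shows that $h_{k'}/h_k=1+o(1)$. Substituting (4), with a smaller $\varepsilon$, into (7) gives (5). ∎

**Corollary 4.** *There is an absolute $\eta_1>0$ such that (3) with $\eta=\eta_1$ implies, for $1\le N\le R$,*
$$p_N\le C\sqrt{d/N}\,\exp\sum_{j:\,d\le2^j\le N/2}\big(\gamma_j^+-\gamma_j^-/6\big),\qquad\gamma_j=2^{-j/2}\max_{2^j\le k\le2^{j+1}}b_k.$$

*Proof.* We may assume that $N/d$ exceeds a large constant. By monotonicity we may also assume $Y_0\ge\sqrt d/2$. Then $p_d\ge1/20$ by (IP), after enlarging $d_0$.

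Apply Lemma 3 with $\varepsilon=p=1/20$. Sum (5) over the dyadic intervals in $[d/\eta_1,\eta_1N]$, and use (4) at both ends. For $k'=2k$, the bracket in (5) lies between $k^{-1/2}/6$ and $k^{-1/2}$. The error terms have bounded sum, and only boundedly many $j$ are omitted. ∎

## 3. Adding ancestors

Take an infinite sequence of independent families without immigration, each with one ancestor. Let $Z_k(u)$ be the total size of generation $k$ in the first $u$ families. Given $A,w,N$, define
$$\mathcal A(u)=\{\exists\,u'\in[u,u+w]:\ Z_{k-1}(u')+Z_k(u')\le2u'+A\text{ for }1\le k\le N\}.$$

**Proposition 5.** *Let $\sqrt u\le A\le u/3$, $\mu=\log(u/A)$, $w\le C_0u/\mu^2$ and $1\le N\le u$. Let $\mathcal G$ be generated by the families with index greater than $u$. The following hold with constants depending only on $C_0$.*

*(a) $P(\mathcal A(u)\mid\mathcal G)\le\Xi A/\sqrt{uN}$ for a random variable $\Xi$ with $E\Xi^2\le C$.*

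*(b) If $N=u$, then for every integer $v\ge0$,*
$$P(\mathcal A(u)\cap\mathcal A(u+v))\le C\,\frac Au\,\exp\big(-c\mu(\sqrt{v/u}\wedge1)\big).$$

*Proof.* (a) Take $R=2u+A$ and $d=\lceil d_0A^2/u\rceil$. The process $Z(u)$ then has $0\le Y_0\le\sqrt d$. We may assume $d\le N$.

Put $G_k(t)=Z_k(u+t)-Z_k(u)-t$. On $\mathcal A(u)$, the process $Z(u)$ survives to time $N$ for the $\mathcal G$-measurable barrier
$$b_k=\max_{0\le t\le w}\frac{-G_{k-1}(t)-G_k(t)}{2\sqrt R}\ge0.$$
We set $b_k=0$ for $k>N$.

The variable $Z_k(1)$ is nonnegative, with mean 1 and second moment $2k+1$. Hence
$$Ee^{-\theta G_k(t)}\le e^{\theta^2(k+1)t}\qquad(\theta\ge0).\tag{9}$$
For the at most $C\mu$ indices $j$ with $d/2<2^j\le N$, put
$$X_j=\frac\mu{\sqrt{R2^j}}\max_{k\le2^{j+1},\,t\le w}(-G_k(t)).$$
The field $G$ is a martingale in each variable. Doob's $L^2$ inequality, applied first in $t$ and then in $k$, and (9) give $Ee^{\theta X_j}\le16e^{C\theta^2}$. By Jensen's inequality,
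$$E\exp\Big(\frac4\mu\sum_jX_j\Big)\le C.\tag{10}$$
The event $\mathcal B=\{\max_jX_j>\eta_1\mu\}$ has probability at most $C\mu e^{-c\mu^2}\le Ce^{-4\mu}$. Outside $\mathcal B$, hypothesis (3) holds and $\gamma_j\le X_j/\mu$. Since $A/\sqrt{uN}\ge e^{-\mu}$, Corollary 4 proves (a) with
$$\Xi=C\exp\Big(\sum_jX_j/\mu\Big)+e^\mu1_{\mathcal B}.$$

(b) By (a), we may assume that $\mu$ is large and $v\ge u/\mu^2$. Define $b'_k$ like $b_k$, but maximize over $v\le t\le v+w$. Define $X_j'$ like $X_j$, using $G_k(v+t)-G_k(v)$ in place of $G_k(t)$. On the intersection in (b), $Z(u)$ survives to time $N$ for the barrier
$$\max\big(-\eta_1\sqrt{k\vee d},\ b_k\wedge b'_k\big).$$

Let $J$ be the set of even $j$ with $ue^{-3\mu/2}\le2^j\le ue^{-\mu}$. Then $|J|\asymp\mu$. For $j\in J$ we have $d\le2^j\le N/2$, the number $2^j$ is large, and $2^j/v$ is small.

Call $j\in J$ *good* if $G_k(v)\ge\sqrt{v2^j}$ for all $2^j-1\le k\le2^{j+1}$. Let $M$ count the good indices, and put $\nu=\eta_1\wedge\sqrt{v/R}$. The new barrier has $\gamma_j\le X_j/\mu$ for all $j$, and $\gamma_j\le X_j'/\mu-\nu$ for good $j$. By Corollary 4, (10) and Hölder's inequality, the probability in (b) is at most
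$$Ce^{-4\mu}+C(A/u)\big(Ee^{-\nu M/3}\big)^{1/2}.$$
It remains to show that $P(M\le c\mu)\le Ce^{-c\mu}$.

Let $(\mathcal F_k)$ be the filtration of the branching process $v+G_k(v)$. Put $y_j=G_{2^{j-1}}(v)^-/\sqrt{v2^j}$. Discard all individuals of generation $2^{j-1}$ beyond the first $v$, and apply (9) to the descendants of the others. This gives
$$y_{j+2}\le y_j/2+e_j,\qquad e_j\ge0,\qquad E[e^{e_j}\mid\mathcal F_{2^{j-1}}]\le C,$$
with $e_j$ measurable for $\mathcal F_{2^{j+1}}$. The first $y_j$ also has a bounded exponential moment. Therefore $E\exp(\frac12\sum_Jy_j)\le C^{|J|}$.

So, for a large constant $K$, at least half of the $j\in J$ have $y_j\le K$, except with probability $e^{-|J|}$. On $\{y_j\le K\}$, monotonicity and (IP) with $R=2v$ give $P(j\text{ good}\mid\mathcal F_{2^{j-1}})\ge c$. Goodness of $j$ is $\mathcal F_{2^{j+1}}$-measurable, so Azuma's inequality finishes the proof. ∎

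## 4. Favourites in a window of levels

Let $\sigma_x(\rho)$ be the time of the $\rho$-th visit to $x$. Call $x$ *favourite at level $\rho$* if $\xi^*(\sigma_x(\rho))=\rho$. A site is favourite at some time exactly when it is favourite at some level. Let $\mathcal V(W)$ be the set of sites that are favourite at some level in $W$. For a large integer $r$, put
$$\lambda=\log r,\qquad w=\lceil r/\lambda^2\rceil.$$

To study one site, we move it to the origin and write $P_x$ for the walk started at $x$. Then
$$E|\mathcal V(W)|=\sum_xP_x(0\in\mathcal V(W)).$$
The path consists of an initial piece from $x$ to $0$, followed by independent excursions. We use the same excursions for all $x$. Let $U^\pm(\rho)$ count the positive and negative ones among the first $\rho-1$. Let $\mathcal H$ be generated by the signs of all excursions and by the path after $\sigma_0(r)$.

We recall the branching description [9]. In a positive excursion, the numbers $Z_k$ of jumps $k\to k+1$ form a family with one ancestor, and site $k\ge1$ is visited $Z_{k-1}+Z_k$ times. An initial piece from $x>0$ adds an immigrant ($\iota=1$) at each step $1\le k\le x$. The total number of visits to $k$ is then $Z_{k-1}+Z_k+1_{k\le x}$. The negative side is symmetric, and the two sides are independent given the signs.

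With $\iota=1$ and $Z_0=0$, the variable $Z_r$ is geometric with mean $r$. By monotonicity and the Markov property, for $\iota=1$ and any $Z_0$,
$$P(Z_k\le3r\text{ for all }k\le x)\le Ce^{-cx/r}.\tag{11}$$

**Lemma 6.** *Fix $T$ and let $r$ be large. Below, $\Xi$ denotes a variable with $E\Xi^2\le C_T$ that does not depend on $x$.*

*(a) Let $1\le N^\pm\le r$. Consider the event that, for some $\rho\in[r,r+Tw]$, the first $\rho-1$ excursions visit no site of $[-N^-,N^+]$ more than $\rho$ times. Its probability given $\mathcal H$ is at most $\Xi/\sqrt{N^-N^+}$.*

*(b) $P_x(0\in\mathcal V[r,r+Tw]\mid\mathcal H)\le\Xi\,r^{-1}e^{-c|x|/r}$.*

*(c) For integers $1\le s\le\lambda^5$,*
$$E\big|\mathcal V[r,r+w]\cap\mathcal V[r+sw,r+(s+1)w]\big|\le Ce^{-c(\sqrt s\wedge\lambda)}.$$

*Proof.* Let $r^*$ be the highest level involved, and put
$$A=\sqrt r+\max_{\rho\le r^*,\,\pm}|2U^\pm(\rho)-\rho|.$$
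Then $EA^4\le C(r^*)^2$. The event $A>r^{0.6}$ has probability at most $\exp(-r^{0.1})$, and is absorbed in all the bounds.

Otherwise, condition on the signs. On each side take $u=U^\pm(r)\sim r/2$, so that $\mu\asymp\lambda$. The event in (a) implies $\mathcal A(u)$ on both sides, with $N=N^\pm\wedge u$ and window length $Tw$. Multiplying the two bounds from Proposition 5(a) proves (a). The initial piece is independent of the excursions, so (a) and (11) give (b).

For (c), use Proposition 5(b) on each side with $v=U^\pm(r+sw)-U^\pm(r)\ge sw/3$. Multiply by (11) and sum over $x$. The factor $EA^2/r\le C(1+s/\lambda^2)$ is absorbed by decreasing $c$. ∎

## 5. The exact first moment

**Proposition 7.** *The limit $H(T)$ exists. If $r\to\infty$ and the integers $w'$ satisfy $w'/w\to T>0$, then $E|\mathcal V[r,r+w']|\to H(T)$. Moreover,*
$$T/(4\pi^2)\le H(T)\le e^{2\sqrt T/\pi}.$$

It follows that $H$ is increasing and subadditive. So $\kappa=\lim H(T)/T=\inf H(T)/T$ exists. The bounds on $\kappa$ in Theorem 1 follow, the upper one by taking $T=\pi^2$.

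*Proof.* For $y\ne0$ and $t\in[0,T]$, write $t'=\lfloor tw'/T\rfloor$ and
$$g_y(t)=\xi(\sigma_0(r+t'),y)-\xi(\sigma_0(r),y)-t'.$$
These functions are $\mathcal H$-measurable. Let $\phi$ be a functional on paths that is Lipschitz for the supremum norm and satisfies $\phi(ag)=a\phi(g)$ for $a\ge0$. Define
$$\mathcal E(\phi)=\{\xi(\sigma_0(r),y)+\phi(g_y)\le r\ \ \forall y\ne0\},\qquad \mathcal E_*=\{\xi(\sigma_0(r),y)\le r-1\ \ \forall y\ne0\}.$$
For $\pi_t(g)=g(t)$, the event $\mathcal E(\pi_t)$ says that $0$ is favourite at level $r+t'$. Exactly one site is the first to receive $r$ visits, so
$$\sum_xP_x(\mathcal E_*)=1.\tag{12}$$

We shall choose $N=o(r)$ below. Put $\Sigma(\mathcal E)=\sum_{|x|>N}P_x(\mathcal E\mid\mathcal H)$. The main claim is
$$\Sigma(\mathcal E(\phi))=e^{-\sqrt{2/\pi}\,E\phi(B)}\,\Sigma(\mathcal E_*)+o_P(1).\tag{13}$$

*Step 1: the barrier.* Given $\mathcal H$, the event $\mathcal E(\phi)$ is the intersection of two independent survival events with $R=r$, one for each side. Up to time $N$, the side containing $x$ has $\iota=1$ and the other has $\iota=0$. On the positive side the barrier up to time $N$ is
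$$b_k=-\frac{\phi(g_k)+\iota}{2\sqrt r}.$$
We use this formula for all $k\le r$ when applying Lemma 3. A star will denote the corresponding quantities for $\mathcal E_*$.

Doob's inequality in both variables gives
$$E\max_{l\le k}\|g_l\|^2\le Cwk,\qquad E\max_{k\le l\le k'}\|g_l-g_k\|^2\le Cw(k'-k+1).\tag{14}$$
Summing over dyadic intervals, $E\max_{k\le r}b_k^2/k\le C/\lambda$. Also $\sup_y\|g_y\|\le r/\lambda$ with probability tending to one, by the maximal inequality for the nonnegative martingales of crossing numbers.

The initial value $Y_0$ is tight. Any fixed number of steps of $Y$ converge to a standard Gaussian random walk, with bounded second moments. Hence we can fix $d$ and $p$ so that, for every $\eta$, the hypotheses of Lemma 3 hold for large $r$ with probability as close to one as we wish. Consequently (4) and (5) hold with $\varepsilon=o_P(1)$ on any range $[K,N]$ with $K\to\infty$ and $N=o(r)$.

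*Step 2: large scales.* Start a branching process from $z$, with immigration during its first $x$ steps. Let $Q_x^\pm(z)$ be the probability that $Z_{k-1}+Z_k$ never exceeds $r(1+\lambda^{-1/2})$, respectively $r(1-\lambda^{-1/2})$. Write $y=(1/2-z/r)^+$. We claim that, uniformly in $z$,
$$Q_0^\pm(z)=2y+O(e_r),\qquad\frac1r\sum_{x\ge1}Q_x^\pm(z)=\frac{y+y^2}2+O(e_r),\tag{15}$$
for some sequence $e_r\to0$.

Indeed, $Z_{\lfloor rt\rfloor}/r$ converges to the diffusion with generator $\zeta\partial_\zeta^2+\iota\partial_\zeta$, and killing occurs at $\zeta=1/2$. The first limit is the gambler's ruin probability. By (11) and dominated convergence, the second is the expected integral of $1-2\zeta$ up to the killing time, for $\iota=1$. Dynkin's formula evaluates it, because
$$(\zeta\partial_\zeta^2+\partial_\zeta)\frac{y+y^2}2=-2y\qquad\text{for }y=\tfrac12-\zeta.$$
Monotonicity in $z$ gives uniformity.

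Now choose $N$ with $N\ge r/\lambda$, $N/r\to0$ and $e_r\sqrt{r/N}\to0$. Apply the Markov property at time $N$, then (15) with $y=Y_N^+/\sqrt r$, and then (4). The conditional probability of surviving forever on the side without immigration is
$$(2+o_P(1))\,h_N/\sqrt r.\tag{16}$$
On the side with immigration, the sum of the corresponding probabilities over starting distances greater than $N$ is
$$(\tfrac12+o_P(1))\,h_N\sqrt r.\tag{17}$$
The same formulas hold with stars.

*Step 3: small scales.* For fixed $K$, the Gaussian limit in Step 1 gives $h_K-h_K^*\to0$ in probability. Choose $K=K_r\to\infty$ so slowly that this remains true and $K\le\lambda$. Corollary 4 and (4) give $h_K^*=O_P(1)$.

*Step 4: intermediate scales.* Fix $\delta\in(0,1)$. Put $k_0=K$ and $k_{j+1}=\min(N,\lfloor(1+\delta)k_j\rfloor)$, stopping at $N$. There are $(1+o(1))\lambda/\log(1+\delta)$ intervals. Sum (5) over them.

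By (14), $\sum_jk_j^{-1/2}\max_{k\le k_{j+1}}|b_k|=O_P(1)$, so the error terms in (5) total $o_P(1)$. Again by (14), replacing each $\tilde b$ by $b_{k_j}$ in the main term causes an error of expected size at most
$$C\sum_j\frac{\sqrt{\delta k_j}}\lambda\cdot\frac\delta{\sqrt{k_j}}\le C\sqrt\delta.$$
Put $\hat g_k=\lambda g_k/(2\sqrt{rk})$. Up to these errors, $\log(h_N/h_K)$ equals
$$-\sqrt{2/\pi}\,\big(1-(1+\delta)^{-1/2}\big)\,\frac1\lambda\sum_j\phi(\hat g_{k_j}).\tag{18}$$

The number of visits to $k\ge1$ in one excursion has mean 1, variance $4k-2$ and third moment $O(k^2)$. Its covariance with the number of visits to $l>k$ is $4k-1$. So Donsker's theorem for triangular arrays shows that $(\hat g_k,\hat g_l)$ converges to two independent Brownian motions whenever $k\to\infty$, $l/k\to\infty$ and $l/w\to0$.

This covers all but $o(\lambda^2)$ pairs of indices in (18). The summands are bounded in $L^2$ by (14). Truncation and Chebyshev's inequality show that their average tends to $E\phi(B)$ in probability. Letting $\delta\to0$, we obtain
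$$h_N/h_K\to\exp\big(-E\phi(B)/\sqrt{2\pi}\big)\quad\text{in probability.}$$
Likewise $h_N^*/h_K^*\to1$. Combining this with Step 3 and multiplying (16) by (17) proves (13).

*Step 5: inclusion–exclusion.* Let $\mathcal E=\{0\in\mathcal V[r,r+w']\}$ and $\Gamma=\{0,T/m,\dots,T\}$. Put $\omega(g)=\sup_{|s-t|\le T/m}|g(s)-g(t)|$. Then
$$\bigcup_{t\in\Gamma}\mathcal E(\pi_t)\subset\mathcal E\subset\bigcup_{t\in\Gamma}\mathcal E(\pi_t-\omega).$$
Since $\mathcal E(\phi)\cap\mathcal E(\phi')=\mathcal E(\phi\vee\phi')$, inclusion–exclusion and (13) give
$$H_m(T)\Sigma(\mathcal E_*)-o_P(1)\le\Sigma(\mathcal E)\le e^{\sqrt{2/\pi}\,E\omega(B)}H_m(T)\Sigma(\mathcal E_*)+o_P(1).$$
By Lemma 6(b), the variables $\Sigma(\mathcal E_*)\le\Sigma(\mathcal E)$ are bounded in $L^2$, and starting points $|x|\le N$ contribute $o(1)$. We may therefore take expectations, and $E\Sigma(\mathcal E_*)\to1$ by (12). As $m\to\infty$, $E\omega(B)\to0$. This proves both convergence statements.

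The upper bound on $H$ follows from $\mathcal E\subset\mathcal E(\min_t\pi_t)$ and $E\min_{t\le T}B_t=-\sqrt{2T/\pi}$. For the lower bound, the factor in (13) for $\phi=\pi_s\vee\pi_t$ is $e^{-\sqrt{|t-s|}/\pi}$. Cauchy–Schwarz for the measure $\Sigma$ gives
$$H_m(T)\ge(m+1)^2\Big/\sum_{s,t\in\Gamma}e^{-\sqrt{|t-s|}/\pi}.$$
Let $m\to\infty$ and use $\int_{\mathbb R}e^{-\sqrt{|t|}/\pi}dt=4\pi^2$. ∎

## 6. A second moment

From now on the walk starts at $0$.

**Lemma 8.** *Let $M=\#\{x\in\mathcal V[r,r+w]:|x|\le r\lambda^{1/10}\}$. Then $EM^2\le C\lambda^{3/5}$.*

*Proof.* Write $\mathcal V=\mathcal V[r,r+w]$. Pairs of sites at distance less than 6 contribute $O(1)$, by Lemma 6(b). Let $y-x=L\ge6$, and put $x'=x+\lfloor L/3\rfloor$ and $y'=y-\lfloor L/3\rfloor$.

Construct the walk from independent stacks of fair signs, using the $j$-th sign at a site for the $j$-th departure from it. The walk observed only while in an interval is determined by the stacks in that interval.

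Let $\mathcal E_x$ be the event that, for some $\rho\in[r,r+w]$, no site of $(-\infty,x']$ has more than $\rho$ visits at time $\sigma_x(\rho)$. Define $\mathcal E_y$ similarly, using $[y',\infty)$. These events depend on disjoint sets of stacks. By Lemma 6(a), each has probability at most $C/\sqrt{r(L\wedge r)}$. Hence
$$P(x,y\in\mathcal V)\le P(\mathcal E_x)P(\mathcal E_y)\le\frac C{r(L\wedge r)}.\tag{19}$$
Pairs with $L>r/\lambda^4$ therefore contribute at most $C\lambda^{1/5}$. It suffices to gain a factor $\lambda^{-1/2}$ in (19) when $L\le r/\lambda^4$, since the remaining sum is then $O(\lambda^{1/10+1-1/2})$.

Let $a(\rho)$ count the jumps $x'\to x'+1$ before $\sigma_x(\rho)$. Let $a'(\rho)$ count the jumps $y'\to y'-1$ before $\sigma_y(\rho)$. Let $\Phi(u)$ be the number of jumps $y'\to y'-1$ already made when the walk is in $(-\infty,x']$ and has made exactly $u$ jumps $x'\to x'+1$.

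The processes $a$, $\Phi$ and $a'$ depend on the stacks in $(-\infty,x']$, $(x',y')$ and $[y',\infty)$ respectively. Each has i.i.d. nonnegative increments, independent of its initial value, with variance $\asymp L$ and third moment $O(L^2)$. The mean increments are $1/2$, $1$ and $1/2$.

Put $\Theta=\sqrt{\lambda wL}=o(w)$. Consider three conditions:

1. $a(r)\ge r/4$.
2. For $0\le t\le w+1$, both $a(r+t)-a(r)$ and $a'(r+t)-a'(r)$ are within $\Theta$ of $t/2$.
3. For $0\le t\le w$, $\Phi(a(r)+t)-\Phi(a(r))$ is within $\Theta$ of $t$.

Condition 1 fails with probability at most $e^{-cr/L}\le e^{-c\lambda^4}$, as in (9). Conditions 2 and 3 fail with probability at most $C/\lambda$, by Kolmogorov's inequality.

The condition on $a$ in 2 is measurable for the $\sigma$-field $\mathcal H$ attached to $x$. By Lemma 6(a) and Cauchy–Schwarz, the probability that it fails and $\mathcal E_x$ occurs is at most $C\lambda^{-1/2}/\sqrt{rL}$. The same holds for $a'$ and $\mathcal E_y$. Using the independence of the three groups of stacks, we obtain
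$$P(\mathcal E_x\cap\mathcal E_y,\text{ and some condition fails})\le C\lambda^{-1/2}/(rL).$$

Suppose that $x$ and $y$ are favourite at levels $\rho$ and $\rho'$ in $[r,r+w]$. Then $\sigma_x(\rho)<\sigma_y(\rho+1)$ and $\sigma_y(\rho')<\sigma_x(\rho'+1)$. Hence
$$\Phi(a(\rho))\le a'(\rho+1),\qquad a'(\rho')\le\Phi(a(\rho'+1)).$$
Under conditions 2 and 3, this forces $|\Phi(a(r))-a'(r)|\le3\Theta+1$.

Condition on the stacks outside $(x',y')$, and assume condition 1. By the Berry–Esseen theorem, the last event has probability at most
$$C\Theta/\sqrt{rL}+C\sqrt{L/r}\le C\lambda^{-1/2}.$$
Multiplying by $P(\mathcal E_x\cap\mathcal E_y)$ gives the required gain. ∎

## 7. Proof of Theorem 1

By Kesten's bounds, the law of the iterated logarithm and (1), the following holds almost surely for all large $\rho$.

**(L)** At every time $n$ with $\xi^*(n)=\rho$, all visited sites satisfy $|x|\le\rho(\log\rho)^{1/20}$, and all favourites satisfy $|x|\ge\rho/(\log\rho)^2$.

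Let $r_1$ be large. Put $\lambda_i=\log r_i$, $w_i=\lceil r_i/\lambda_i^2\rceil$ and $r_{i+1}=r_i+w_i$. Then $\lambda_{i+1}-\lambda_i\sim\lambda_i^{-2}$, so $\lambda_i^3\sim3i$. Define
$$D_i=\#\big\{x\in\mathcal V[r_i,r_{i+1})\setminus\mathcal V[r_{i+1},r_i\lambda_i^3]:\ |x|\le r_i\lambda_i^{1/10}\big\}.$$
By (L), for large $i$, $D_i$ counts exactly the sites whose last level as a favourite lies in $[r_i,r_{i+1})$.

Define $I=I(n)$ by $r_I\le\xi^*(n)<r_{I+1}$, and let $I'$ be the largest index with $r_{I'}\le r_I\lambda_I^3$. Again by (L),
$$\sum_{i<I}D_i-O(1)\le\alpha(n)\le\sum_{i\le I'}D_i+O(1).$$
Since $\lambda_I\sim\frac12\log n$, we have $I\sim I'\sim(\log n)^3/24$. So it suffices to prove that $I^{-1}\sum_{i\le I}D_i\to\kappa$ almost surely as $I\to\infty$.

*The mean.* By Lemma 6(b), dropping the restriction on $|x|$ changes $ED_i$ by $o(1)$. Fix an integer $T\ge2$. By Lemma 6(c), replacing $r_i\lambda_i^3$ by $r_i+Tw_i$ then changes the mean by at most $C\sum_{s\ge T}e^{-c\sqrt s}+o(1)$. The resulting count is
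$$|\mathcal V[r_i,r_i+Tw_i]|-|\mathcal V[r_{i+1},r_i+Tw_i]|.$$
Its mean tends to $H(T)-H(T-1)$, by Proposition 7. Letting $T\to\infty$ shows that $ED_i$ and $H(T)-H(T-1)$ have a common limit. This limit must be $\kappa$.

*Decoupling.* Let $\theta(\rho)=\min\{n:\xi^*(n)\ge\rho\}$. Let $\tilde D_i$ be $D_i$ computed for the walk restarted and recentred at time $\theta(r_i/\lambda_i^3)$. It has the same law as $D_i$.

By (L), for large $i$, the discarded visits concern only sites with $|x|\le r_i\lambda_i^{-5/2}$. None of these is favourite at any level $\rho\ge r_i$. Discarding those visits therefore changes neither the maximum nor the maximizers at such levels. The spatial restriction is eventually void for both walks. Hence $\tilde D_i=D_i$ for all large $i$, almost surely.

The variable $\tilde D_i$ is independent of the path up to $\theta(r_i/\lambda_i^3)$, and is determined by the path up to $\theta(2r_i\lambda_i^3)$. So for $i,j\le I$, the variables $\tilde D_i$ and $\tilde D_j$ are independent when $|i-j|\ge CI^{2/3}\log I$. Lemma 8 gives $E\tilde D_i^2\le CI^{1/5}$. Therefore
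$$\operatorname{Var}\sum_{i\le I}\tilde D_i\le CI^{28/15}\log I.$$
Chebyshev's inequality and Borel–Cantelli give the required convergence along $I=m^{10}$. Monotonicity of the partial sums extends it to all $I$. ∎

## 8. Proof of Theorem 2

Consider skew Brownian motion started at $0$. By symmetry take $\beta\ge1/2$, which includes Brownian motion. Call $x$ a *near-favourite* at time $t$ if $\ell(t,x)\ge\ell^*(t)-t^{1/3}$. We prove the theorem for every choice of near-favourites. By (2), this also proves it for the walk.

Put $\psi(\varepsilon)=\varepsilon^{q/2}\log^2\varepsilon$. The integral in the theorem converges exactly when $\sum_i\psi(f(4^i))<\infty$.

### Preliminary estimates

Let $\Lambda(u,x)$, $x\ge0$, be Brownian local time at $x$ when the local time at $0$ first exceeds $u$. It has stationary independent increments in $u$. In $x$, it is a squared Bessel process of dimension zero started at $u$.

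Let $t_\rho$ be the right-continuous inverse of $\ell(\cdot,0+)$. We have $\ell(t,0-)=\hat\beta\,\ell(t,0+)$ with $\hat\beta=(1-\beta)/\beta$ [3, Theorem 2.1]. The excursion construction gives, for $x>0$,
$$\ell(t_\rho,x)=\Lambda^+(\rho,x),\qquad\ell(t_\rho,-x)=\Lambda^-(\hat\beta\rho,x),$$
where $\Lambda^\pm$ are independent copies of $\Lambda$. For $\varepsilon>0$, the outward excursions from $\varepsilon$ and $-\varepsilon$, indexed by local time there, also give independent copies of $\Lambda$. These are independent of the process observed only while in $[-\varepsilon,\varepsilon]$.

Put $m(u)=\sup_{x\le1}\Lambda(u,x)-u$. For small $\delta$, $w=\log^{-2}\delta$, $u\in[1/4,2]$ and $0\le s\le1/w$, we have
$$P\Big(\inf_{u\le u'\le u+w}m(u')\le\delta\Big)\le C\delta,\qquad P\big(m(u)\le\delta,\ m(u+sw)\le\delta\big)\le C\delta e^{-c\sqrt s}.\tag{20}$$
To see this, note that $2Z_{\lfloor nx\rfloor}(\lfloor nu/2\rfloor)/n$ converges to $\Lambda(u,x)$ as a process in $x$, jointly for finitely many $u$. Apply Proposition 5 with $\lfloor nu/2\rfloor$ ancestors, the same number of generations, and $A=2\delta n$. Finite sets of $u'$ suffice, because $m$ is right-continuous.

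Covering $[1/4,2]$ by intervals of length $w$ gives, for $q$ independent copies of $m$ and all $\delta>0$,
$$P\big(\exists u\in[1/4,2]:\text{ all }q\text{ copies satisfy }m(u)\le\delta\big)\le C\delta^q(1+\log^2\delta).\tag{21}$$

### The convergent case

We first show that, for small $\varepsilon$ and all $K>0$,
$$P\Big(\exists t\ge K:\ \ell^*(t)\in[1,2],\ \sup_{|x|\le\varepsilon}\ell(t,x)\ge\ell^*(t)-\sqrt\varepsilon\Big)\le C\psi(\varepsilon)\min(1,1/K).\tag{22}$$
Let
$$a=\sqrt\varepsilon+\max_\pm\sup_{u\le2,\,x\le\varepsilon}|\Lambda^\pm(u,x)-u|.$$
Doob's inequality in both variables gives $Ea^2\le C\varepsilon$. In particular $P(a>1/4)\le C\varepsilon$.

Suppose that $a\le1/4$ and that $t$ is as in (22). Put $\rho=\ell(t,0+)$. Then $\ell^*(t)\le\rho+a$ and $\ell(t,\varepsilon)>\rho-a$. So the copy of $m$ attached to $\varepsilon$ satisfies $m(\rho-a)\le2a$, with $\rho-a\in[1/2,2]$. If $q=2$, so does the copy attached to $-\varepsilon$. These copies are independent of $a$. Hence (21) and $a\ge\sqrt\varepsilon$ give the bound $C\psi(\varepsilon)$.

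The events just used depend only on the process observed in $[-2,2]$. If $t\ge K\ge20$ and $\ell^*(t)\le2$, the process has reached distance $K/4$ from the origin. Thus an outward excursion from $2$ or $-2$, with local time label at most 2, has reached that distance. This is an independent event of probability at most $C/K$, which proves (22).

Now suppose that $\varepsilon_i=f(4^i)$ satisfies $\sum\psi(\varepsilon_i)<\infty$. Increasing $f$, we may assume that $f(t)\ge(\log t)^{-3}$ for large $t$. Monotonicity and summability give $\varepsilon_i\le C/i$.

Suppose that a near-favourite at a time $t\in[4^i,4^{i+1}]$ has $|x|\le\sqrt tf(t)$. Choose $j\in\mathbb Z$ with $\ell^*(t)\in[2^{i-j},2^{i-j+1}]$. By Kesten's bounds, $2^{|j|}\le\log^2i$ for large $i$. After Brownian scaling by $2^{i-j}$, the event in (22) occurs with $\varepsilon=2^{j+1}\varepsilon_i$ and $K=4^j$. Its probability is at most
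$$C\psi(\varepsilon_i)\,2^{jq/2}\min(1,4^{-j}),$$
which is summable over $i$ and $j$. By Borel–Cantelli, the liminf is at least 1. Applying this to every integer multiple of $f$ shows that it is infinite.

### The divergent case

Let $\varepsilon$ be small, $\delta=\sqrt\varepsilon$ and $\rho\in[1,2]$. Let $F(\rho)$ be the event
$$\rho+\delta\le\ell^*(t_\rho)\le\rho+2\delta,\qquad\sup_{|x|>\varepsilon}\ell(t_\rho,x)\le\rho+\delta/2,\qquad t_\rho\ge1.$$
We claim that $P(F(\rho))\ge c\delta^q$. Require the following of $\Lambda^+(\rho,\cdot)$, in order.

* Its maximum on $[0,\varepsilon]$ lies in $[\rho+\delta,\rho+2\delta]$, and its value at $\varepsilon$ lies in $[\rho-2\delta,\rho-\delta]$. This has probability at least $c$.
* It then hits $1/2$ before $\rho$. This has conditional probability at least $c\delta$.
* It then stays below 1 and has integral at least 1. This has conditional probability at least $c$.

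Independently, the negative side stays below $\rho+\delta/2$ with probability $1-\hat\beta\rho/(\rho+\delta/2)\ge c\delta^{q-1}$. This proves the claim.

Take $\rho_i=1+i\log^{-2}(2\delta)\in[1,2]$. By (20),
$$P(F(\rho_i)\cap F(\rho_j))\le C\delta^qe^{-c\sqrt{|i-j|}}.$$
The second moment inequality now gives
$$P\Big(\bigcup_iF(\rho_i)\Big)\ge c\psi(\varepsilon).\tag{23}$$

Assume that the integral diverges. Choose $\varepsilon_k=o(f(4^k))$ with $\sum\psi(\varepsilon_k)=\infty$. Discard the indices with $\varepsilon_k<k^{-3}$, which contribute a finite sum. Let $F_k$ be the event in (23), with $\varepsilon=\varepsilon_k$, for the process rescaled by $2^k$. It is determined by time $t_{2^{k+1}}$.

Let $l\ge k+2$. On $F_l$, the process after $t_{2^{k+1}}$, rescaled by $2^l$, satisfies the event in (21) with $\delta=2\sqrt{\varepsilon_l}+2^{k+1-l}$. Therefore
$$P(F_k\cap F_l)\le CP(F_k)\big(P(F_l)+2^{-(l-k)/2}\big).$$
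By the Kochen–Stone lemma, infinitely many $F_k$ occur with positive probability.

In that case there is $c\in(0,1)$ such that, for infinitely many $k$, some $\rho\in[2^k,2^{k+1}]$ satisfies
$$t_\rho\ge c4^k,\qquad\ell^*(t_\rho)-\sup_{|x|>2^k\varepsilon_k}\ell(t_\rho,x)\ge c2^k/k^2.\tag{24}$$
Changing the excursions with labels in a bounded interval changes all $t_\rho$ and $\ell(t_\rho,x)$ by a bounded amount. So the existence of such a $c$ is a tail event. By Kolmogorov's zero–one law it has probability one.

Since $(t_\rho)$ is a stable subordinator of index $1/2$, almost surely $t_\rho\le\rho^{2.1}$ for large $\rho$. Thus the gap in (24) eventually exceeds $t_\rho^{1/3}$. At these times, every near-favourite satisfies
$$|x|\le2^k\varepsilon_k=o\big(2^kf(4^k)\big).$$
The monotonicity assumptions give $\sqrt{t_\rho}\,f(t_\rho)\ge\sqrt c\,2^kf(4^k)$. Hence the liminf is zero. ∎
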